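\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\OL}{\mathcal{O}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\ssi}{\mathrm{ss}}
\newcommand{\MW}{{}^{M}W}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

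\title{Galois representations of weakly regular weight are de Rham}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $p$-adic Galois representations attached to weakly regular, odd, conjugate self-dual cusp forms on $\GL_n$, the analogues in higher rank of modular forms of weight one, are de Rham at $p$. If the level is prime to $p$, they are crystalline, with the expected Frobenius eigenvalues.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

Let $F$ be a CM field with maximal totally real subfield $F^+$, let $p$ be any prime, and fix $\iota:\Qpbar\simeq\C$. Let $\pi$ be a cuspidal automorphic representation of $\GL_n(\A_F)$ with $\pi^c\simeq\pi^\vee$. Suppose that $\pi$ is algebraic, so that its infinitesimal character at $\tau:F\to\C$ is given by numbers
$$\lambda_{\tau,1}\ge\dots\ge\lambda_{\tau,n}\quad\text{in }\tfrac{n-1}{2}+\Z.$$
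Following Fakhruddin and Pilloni \cite[\S9]{FP}, we call $\pi$ \emph{weakly regular} if no number occurs more than twice in any of these lists, and \emph{odd} if the Asai $L$-function $L(s,\pi,\mathrm{As}^{(-1)^{n-1}})$ has a pole at $s=1$. Such representations descend to non-degenerate limits of discrete series on unitary groups. If a number is repeated, they occur in the coherent cohomology of Shimura varieties but not in their \'etale cohomology. The first example comes from a modular form of weight one.

By the work of Goldring--Koskivirta \cite{GK}, Pilloni--Stroh \cite{PS} and Fakhruddin--Pilloni \cite{FP}, there is a continuous semisimple representation
$$r_\iota(\pi):G_F\to\GL_n(\Qpbar)$$
which, at almost all places $v$, is unramified and corresponds to $\iota^{-1}\rec(\pi_v|\det|^{(1-n)/2})$. It is constructed by congruences, which say very little about its behaviour at $p$. It is pointed out in \cite[\S1]{FP} that $r_\iota(\pi)$ is not known to be de Rham. Our main theorem settles this.

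\begin{theorem}\label{main}
Let $\pi$ be a conjugate self-dual, algebraic, weakly regular, odd, cuspidal automorphic representation of $\GL_n(\A_F)$, and let $v\mid p$ be a place of $F$.
\begin{enumerate}
\item The representation $r_\iota(\pi)|_{G_{F_v}}$ is de Rham, with $\tau$-Hodge--Tate weights $\frac{n-1}{2}-\lambda_{\tau,i}$.
\item It is crystalline if $\pi_v$ is unramified, and semistable if $\pi_v$ has an Iwahori fixed vector.
\item If $\pi_v$ is a subquotient of a principal series, then
$$\WD\big(r_\iota(\pi)|_{G_{F_v}}\big)^{\ssi}\simeq\iota^{-1}\rec\big(\pi_v|\det|^{(1-n)/2}\big)^{\ssi}.$$
For arbitrary $\pi_v$, this holds after restriction to the Weil group of any finite Galois extension of $F_v$ over which $\rec(\pi_v)^{\ssi}$ is a sum of characters.
\end{enumerate}
\end{theorem}

Here the cyclotomic character has Hodge--Tate weight $-1$, uniformizers correspond to geometric Frobenius elements, and $\ssi$ forgets the monodromy operator and semisimplifies. There is no hypothesis on $p$, on the residual representation, or on the irreducibility of $r_\iota(\pi)$. The theorem extends to weakly regular, odd, essentially (conjugate) self-dual representations over CM or totally real fields, in the sense of \cite[\S9]{FP}: make a quadratic base change split at $v$, and twist by an algebraic Hecke character. In particular, all of these Galois representations are geometric in the sense of Fontaine and Mazur.

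\medskip

The closest earlier result is due to Boxer and Pilloni \cite[\S6.11]{BP}. They determine the generalized Hodge--Tate weights, and prove local-global compatibility at $v$ when $\pi_v$ is an irreducible principal series induced from \emph{pairwise distinct} characters. For results of the same kind on Hilbert and Siegel forms of low weight, see \cite{Jorza,MokCM,Newton}. These arguments rest on Kisin's continuation of crystalline periods \cite{Kisin}, which supplies one period for each distinct eigenvalue of Frobenius. This falls short for repeated eigenvalues, which one does not know how to exclude even for unramified $\pi_v$, and for Steinberg representations. Repeated eigenvalues are also the essential difficulty in the theorem of Calegari and Specter \cite{CS} that the determinant on the Hecke algebra of Katz forms of weight one is unramified at $p$. They overcome it by doubling.

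\medskip

We proceed differently. To obtain $n$ periods at once, one would like to approximate $\pi$ by regular forms for which $n$ Hodge--Tate weights stay fixed. This is impossible in rank $n$, so we replace $\pi$ by
$$\pi\boxplus\chi_1\boxplus\dots\boxplus\chi_{2N},$$
where the $\chi_i$ are Hecke characters of very large and very small weights. This sum occurs in the coherent cohomology of a unitary Shimura variety of rank $n+2N$, in a degree which is \emph{bounded independently of $N$}. In higher Coleman theory \cite{BP}, a class of degree $d$ comes from a Weyl element of length $d$, and for large $N$ such an element fixes the first $n$ coordinates. This lets us deform the class while the first $n$ weights stay fixed (Theorem~\ref{approx}). We choose the refinement in which the Frobenius eigenvalues of $\pi_v$ come first. The fixed weights need not be those of $\pi$, but the $n$ periods which survive in the limit must belong to $r_\iota(\pi)$.

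Families with several constant weights, passing through a reducible point with a critical refinement, were used by Skinner and Urban \cite{SU}, and their periods were studied by Liu \cite{Liu}. The use of Euler characteristics to produce families follows Urban \cite{Urban}. The limits of the method are described in Remark~\ref{limits}.

\section{Semistable periods}

Let $K/\Q_p$ be finite, with maximal unramified subfield $K_0$ of degree $f$. Let $E/\Q_p$ be a sufficiently large finite extension. For a representation $V$ of $G_K$ over $E$, the module $D_\st(V)$ is free over $K_0\otimes E$, and we put
$$P_V(X)=\det\big(X-\varphi^f\mid D_\st(V)\big)\in E[X].$$
Thus $V$ is semistable if and only if $\deg P_V=\dim V$, and then $P_V$ is the characteristic polynomial of geometric Frobenius on $\WD(V)$. Since $D_\st$ is left exact, $P_V$ divides $P_{V'}P_{V''}$ whenever $V$ is an extension of $V''$ by $V'$.

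The next proposition is a variant of the main result of \cite{Liu}. We give a short proof of the form that we need.

\begin{prop}\label{periods}
Let $r_j:G_K\to\GL_m(\OL_E)$ be semistable representations converging uniformly to $r$. Suppose that all Hodge--Tate weights of all $r_j$ are at least $-k$. Suppose also that $\prod_{i=1}^n(X-\alpha_{i,j})$ divides $P_{r_j}$, where $\alpha_{i,j}\in E^\times$ converges to $\alpha_i\in E^\times$. Then $\prod_{i=1}^n(X-\alpha_i)$ divides $P_r$.
\end{prop}

\begin{proof}
It suffices to treat the case where all the $\alpha_i$ are equal to one number $\alpha$.

Write $B_\st=B_\cris[u]$ with $u=\log[p^\flat]$, and let $U\subset B_\st$ be the $\Q_p$-span of the $(u/t)^i$ for $0\le i<m$. This is a semistable representation with Hodge--Tate weights $0,\dots,m-1$, and $\varphi$ fixes it pointwise. As $B_\cris\otimes U$ is the kernel of $N^m$, we have $D_\st(V)=D_\cris(V\otimes U)$ for every $V$ of dimension $m$. By Berger's theorem \cite{Berger}, the right side is $D_\rig(V\otimes U)[1/t]^\Gamma$. The $\varphi$-submodule
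$$D^{(k)}(V)=\big(t^{-k}D_\rig(V\otimes U)\big)^\Gamma\subset D_\st(V)$$
is all of $D_\st(V)$ if $V$ is semistable with Hodge--Tate weights at least $-k$.

For $z\in\mathbf G_m^n$, put $Q_z=\prod(X-z_i)$, and let $\Delta_z$ be the $\varphi$-module over $K_0\otimes E$ with one generator and the relation $Q_z(\varphi^f)=0$. It is free of rank $fn$. Let $\Gamma$ act trivially on it. Then
\begin{equation}\label{hzero}
H^0_{\varphi,\Gamma}\big(\Delta_z^\vee\otimes t^{-k}D_\rig(V\otimes U)\big)=D^{(k)}(V)^{Q_z(\varphi^f)=0}.
\end{equation}
The $(\varphi,\Gamma)$-modules on the left form a family over the product of $\mathbf G_m^n$ with the rigid space of framed deformations of the reduction of $r$. By \cite[Theorems 4.4.3 and 4.4.5]{KPX}, the cohomology of such a family is computed by a perfect complex whose formation commutes with base change. The locus where \eqref{hzero} has dimension at least $fn$ is therefore Zariski closed. It contains $(r_j,(\alpha_{i,j})_i)$ for large $j$, so it contains the limit $(r,(\alpha,\dots,\alpha))$. Thus the kernel of $(\varphi^f-\alpha)^n$ on $D_\st(r)$ has rank at least $n$ over $K_0\otimes E$.
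\end{proof}

\section{Coherent cohomology}

In this section we assume that $F^+\ne\Q$ and that every $p$-adic place of $F^+$ splits in $F$. Choose a set $S_p$ containing one place of $F$ above each $p$-adic place of $F^+$. Let $\Phi$ be the CM type consisting of those $\tau$ for which $\iota^{-1}\tau$ induces a place $v\in S_p$; we then write $\tau\mid v$.

Let $m\ge2$, $a=\lceil m/2\rceil$ and $b=\lfloor m/2\rfloor$. Let $G$ be the restriction of scalars to $\Q$ of the quasi-split unitary group of rank $m$ for $F/F^+$. Then
$$G(\Q_p)=\prod_{v\in S_p}\GL_m(F_v),\qquad G_\C=\prod_{\tau\in\Phi}\GL_m.$$
The group $G$ has a Shimura datum of abelian type whose Hodge cocharacter has centralizer $M=(\GL_a\times\GL_b)^\Phi$. We use the diagonal torus $T$ and the upper triangular Borel subgroup. Let $W=S_m^\Phi$ and $W_M$ be the Weyl groups, let $\MW$ be the set of minimal length representatives of $W_M\backslash W$, and let $\rho$ be half the sum of the positive roots. Put $\X=X^*(T)+\rho$. We regard elements of $X^*(T)=(\Z^m)^\Phi$ also as characters of $T(\Q_p)$.

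Fix a neat level $K^pK_p$, where $K_p$ is the subgroup of Iwahori type used in \cite[\S1.1]{BP}. Let $X$ be a smooth projective toroidal compactification of the Shimura variety, $D$ its boundary, and $\mathrm{pr}:X\to X^{\min}$ the map to the minimal compactification. We index automorphic vector bundles by strictly $M$-dominant elements $h\in\X$. In the notation of \cite{BP}, the bundle $\V(h)$ is the canonical extension of $\V_\kappa$, where $h=-w_{0,M}(\kappa+\rho)$. \emph{Interior cohomology} means the image of $H^*(X,\V(h)(-D))$ in $H^*(X,\V(h))$.

\begin{fact}[{\cite[\S\S2--3]{Harris}, see also \cite[\S1.1]{BP}}]\label{aut}
Every system of Hecke eigenvalues in the interior cohomology of $\V(h)$ comes from a discrete automorphic representation with infinitesimal character $h$. If $w\in\MW$ and $w^{-1}h$ is dominant, then there is a (limit of) discrete series $\Pi(h,w)$ of $G(\R)$, with infinitesimal character $h$, such that every cuspidal representation with this archimedean component contributes to the interior cohomology of $\V(h)$ in degree $\ell(w)$.
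\end{fact}

\subsection{Higher Coleman theory}

Let $S$ be a finite set of places of $F^+$ containing the $p$-adic places and those at which $F$ or the level is ramified. Let $\T^S$ be the spherical Hecke algebra at the split places outside $S$, and put $\T=\T^S\otimes E[T(\Q_p)]$. An \emph{eigensystem} is a homomorphism $x=(\theta,\delta):\T\to\Qpbar$. For a complex $Y$ with an action of $\T$, we write $H^i(Y)_x$ for the generalized eigenspace, and put
$$\chi_x(Y)=\sum(-1)^i\dim H^i(Y)_x.$$
For $\eta\in X^*(T)$, let $Y\langle\eta\rangle$ be $Y$ with the action of $T(\Q_p)$ multiplied by $\eta$. Fix $\gamma\in T(\Q_p)$ with $\val(\alpha(\gamma))>0$ for all positive roots $\alpha$. Slopes are taken with respect to $\gamma$, and $g\mapsto\langle g,\gamma\rangle$ is the linear form extending $\eta\mapsto\val(\eta(\gamma))$.

We use the ``$+$'' theory of \cite{BP}. Let $C(h)$ and $C'(h)$ be the finite slope parts of $R\Gamma(X,\V(h)(-D))$ and $R\Gamma(X,\V(h))$. For $w\in\MW$ and $g\in\X$, put
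$$C_w(h)=R\Gamma_w(K^p,\kappa,cusp)^{+,fs},\qquad
B_w(g)=R\Gamma_{w,an}(K^p,g-\rho,cusp)^{+,fs}\langle\rho-g\rangle.$$
Define $C'_w(h)$ and $B'_w(g)$ in the same way without the cuspidality condition. The group $T(\Z_p)$ acts trivially on the cohomology of all these complexes, and the generalized eigenspaces are finite dimensional.

\begin{fact}[Boxer--Pilloni]\label{BPfacts}
The following statements hold $\T$-equivariantly.
\begin{enumerate}
\item There is a spectral sequence $E_1^{i,j}=\bigoplus_{\ell(w)=i}H^{i+j}(C_w(h))\Rightarrow H^{i+j}(C(h))$, which maps to the analogous spectral sequence for $C'(h)$.
\item $H^i(C_w(h))=0$ for $i>\ell(w)$, and $H^i(C'_w(h))=0$ for $i<\ell(w)$.
\item $C_w(h)$ and $C'_w(h)$ are the finite slope parts of the cohomology of $\V(h)(-D)$ and $\V(h)$ with support conditions pulled back from $X^{\min}$.
\item The locally analytic BGG resolution for $M$ resolves $\V(h)$ by the Banach sheaves which define the $B_w(w^{-1}uh)$, for $u\in W_M$, placed in degree $\ell(u)$. This gives a spectral sequence $\bigoplus_{\ell(u)=i}H^j(B_w(w^{-1}uh))\Rightarrow H^{i+j}(C_w(h))$, and similarly for $C'_w(h)$.
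\item There is a constant $c$ such that, for all $w$ and $g$, every slope of $B_w(g)$ is at least $-\langle g,\gamma\rangle-c$.
\item Let $g\in\X$, $\eta\in X^*(T)$ and $s\in\R$. There is a closed disc $\Omega$ around $0$, and a perfect complex over $\OL(\Omega)$ with an action of $\T$, whose derived fibre at each sufficiently divisible integer $t$ (including $0$) is the slope $\le s$ part of $B_w(g+t\eta)\langle t\eta\rangle$. The same holds for $B'_w$.
\end{enumerate}
\end{fact}

For (1) and (2) see \cite[\S1.2]{BP}. Statement (3) is the definition, since the Hodge--Tate period map factors through $X^{\min}$. For (4)--(6) see \cite[\S\S1.4 and 6]{BP}. Statement (6) is the restriction of their families to the disc of weights $z\mapsto(g-\rho)(z)\exp(t\log\eta(z))$.

We shall localize families at an eigensystem as follows.

\begin{lemma}\label{split}
Let $\mathcal Y_1,\dots,\mathcal Y_r$ be perfect complexes over $\OL(\Omega)$ with actions of $\T$, and let $x$ be an $E$-valued eigensystem. After shrinking $\Omega$, there are direct summands $\mathcal Y_{i,x}\subset\mathcal Y_i$, respected by equivariant maps, with the following properties. For each $t\in\Omega(E)$ there is a finite set $\Sigma_t$ of eigensystems such that the fibre of $\mathcal Y_{i,x}$ at $t$ is the sum of the generalized eigenspaces of the fibre of $\mathcal Y_i$ for $y\in\Sigma_t$. We have $\Sigma_0=\{x\}$. If $t_j\to0$ and $y_j\in\Sigma_{t_j}$, then the $y_j$ take values in a single finite extension of $E$, and converge pointwise to $x$.
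\end{lemma}

\begin{proof}
Let $R$ be the image of $\OL(\Omega)\otimes\T$ in the endomorphism ring of $\bigoplus\mathcal Y_i$ in the derived category. It is a finite $\OL(\Omega)$-algebra. We may assume that $x$ is a point of $R$ above $0$, since otherwise we can take the summands to be zero. The local ring of $\Omega$ at $0$ is henselian. After shrinking $\Omega$, we thus have $R=R_x\times R'$, where $x$ is the only point of $R_x$ above $0$. The corresponding idempotent defines the summands, and $\Sigma_t$ is the set of points of $R_x$ above $t$. These points have bounded degree, and $E$ has only finitely many extensions of bounded degree. Finally, for $f\in R_x$ some power of $f-x(f)$ is divisible by the coordinate $t$, so $y_j(f)\to x(f)$.
\end{proof}

\subsection{The boundary}

For subsets $I\subset\{1,\dots,a\}$ and $J\subset\{a+1,\dots,m\}$, put
$$h_\tau(I,J)=\sum_{i\in I}h_{\tau,i}-\sum_{j\in J}h_{\tau,j}.$$
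Fix distinct $\tau_1,\tau_2\in\Phi$. Let $\mathcal L$ be the finite set of linear forms
$$h\mapsto h_{\tau_1}(I,J)-h_{\tau_2}(I',J'),\qquad |I|=|J|=|I'|=|J'|\ge1.$$
The next lemma generalizes the fact that Hilbert modular forms of non-parallel weight are cuspidal.

\begin{lemma}\label{boundary}
There is a constant $c'$ with the following property. If $|L(h)|>c'$ for all $L\in\mathcal L$, then $C(h)\to C'(h)$ and all the maps $C_w(h)\to C'_w(h)$ are quasi-isomorphisms.
\end{lemma}

\begin{proof}
We first show that $H^*(D,\V(h)|_D)=0$. By Harris and Zucker \cite[\S3.2]{HZ}, this is the abutment of the nerve spectral sequence. Its terms are indexed by proper rational parabolic subgroups and by certain elements $u\in W_M$. Each parabolic is subordinate to a maximal one with Levi factor $\GL_r(F)\times U(m-2r)$, where $1\le r\le b$. The corresponding term is built from a tensor product, one factor of which is $H^*(\Gamma,\Lambda)$. Here $\Gamma$ is an arithmetic subgroup of a Levi subgroup of $\GL_r(F)$, and $\Lambda$ is the irreducible algebraic representation whose highest weight is obtained from $u(\kappa+\rho)-\rho$ by restriction along the Cayley transform.

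The centre of $\Gamma$ contains a subgroup of finite index in the scalars $\OL_{F^+}^\times$. The Cayley transform sends a scalar $\epsilon$ to the element of $T(\C)$ whose $\tau$-component has $r$ entries $\tau(\epsilon)$ in the block $\GL_a$, has $r$ entries $\tau(\epsilon)^{-1}$ in the block $\GL_b$, and has all other entries $1$. Hence $\epsilon$ acts on $\Lambda$ by $\prod_\tau\tau(\epsilon)^{e_\tau}$, where
$$e_\tau=\pm h_\tau(I_\tau,J_\tau)+O(1),\qquad |I_\tau|=|J_\tau|=r.$$
The sign is independent of $\tau$, and the error is bounded in terms of $m$. If $c'$ is large, then $e_{\tau_1}\ne e_{\tau_2}$. By Dirichlet's unit theorem, some central element of $\Gamma$ then acts on $\Lambda$ by a scalar different from $1$. Thus $H^*(\Gamma,\Lambda)=0$, which proves the claim.

A power of the log canonical bundle of $X$ is the pullback of an ample bundle $\omega$ on $X^{\min}$. Tensoring with $\mathrm{pr}^*\omega$ changes $h$ by a character of $M$ which is the same at every $\tau$, so it does not change any $L(h)$. For large $k$ we therefore have
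$$H^0\big(X^{\min},R^i\mathrm{pr}_*(\V(h)|_D)\otimes\omega^k\big)=H^i\big(D,\V(h)\otimes\mathrm{pr}^*\omega^k|_D\big)=0.$$
It follows that $R\mathrm{pr}_*(\V(h)|_D)=0$, and we conclude by Fact~\ref{BPfacts}(3).
\end{proof}

In irregular weight, a classical eigenclass typically occurs in several degrees and contributes nothing to the Euler characteristic of $C(h)$. This cancellation does not happen on a single Bruhat cell.

\begin{prop}\label{euler}
If $x$ occurs in the interior cohomology of $\V(h)$ in degree $d$, then $\chi_x(C_w(h))\ne0$ for some $w\in\MW$ of length $d$.
\end{prop}

\begin{proof}
By Fact~\ref{BPfacts}(2), the filtrations defined by the two spectral sequences in Fact~\ref{BPfacts}(1) satisfy $F^dH^d(C(h))=H^d(C(h))$ and $F^{d+1}H^d(C'(h))=0$. So the map $H^d(C(h))\to H^d(C'(h))$ factors through the map on $E_\infty^{d,0}$. Hence there is a $w$ of length $d$ for which
\begin{equation}\label{nonzero}
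H^d(C_w(h))_x\longrightarrow H^d(C'_w(h))_x
\end{equation}
is non-zero.

Let $e$ be the character of $M$ given by the determinant of the block $\GL_b$ at $\tau_1$. Twisting by a character of $M$ commutes with the differentials of the BGG resolution. We may therefore twist the resolution of $\V(h)$ by the family of characters interpolating the multiples $te$. The terms of the twisted complex are the Banach sheaves which define the families of Fact~\ref{BPfacts}(6), for $g=w^{-1}uh$ and $\eta=w^{-1}e$. Take hypercohomology, with and without the cuspidality condition, and pass to slope $\le s$, where $s$ is the slope of $x$. We obtain a map $\mathcal C\to\mathcal C'$ of complexes over a disc $\Omega$. They are iterated cones of the complexes of Fact~\ref{BPfacts}(6), and so are perfect. The fibre of this map at a sufficiently divisible integer $t$ is the slope $\le s$ part of
$$C_w(h+te)\langle t\eta\rangle\longrightarrow C'_w(h+te)\langle t\eta\rangle.$$
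Apply Lemma~\ref{split} to get $\mathcal C_x\to\mathcal C'_x$.

Localize at $0$, so that the base is a discrete valuation ring. By Fact~\ref{BPfacts}(2), the minimal free complexes representing $\mathcal C_x$ and $\mathcal C'_x$ lie in degrees $\le d$ and $\ge d$ respectively. Thus $H^d(\mathcal C_x)$ surjects onto $H^d(C_w(h))_x$, and $H^d(\mathcal C'_x)$ is torsion free. As \eqref{nonzero} is non-zero, $H^d(\mathcal C'_x)$ is non-zero, and so it has positive rank.

On the other hand, $L(e)\ne0$ for all $L\in\mathcal L$. By Lemma~\ref{boundary}, the cone of $\mathcal C_x\to\mathcal C'_x$ has acyclic fibre at any sufficiently divisible integer $t$ of large absolute value. The cone is therefore generically acyclic. So the generic fibre of $\mathcal C_x$ has cohomology only in degree $d$, where it is non-zero. Since the Euler characteristic of a perfect complex on $\Omega$ is constant, $(-1)^d\chi_x(C_w(h))>0$.
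\end{proof}

\subsection{Deformations with constant weights}

The following theorem is the key step. It says that a class whose degree is small compared to the rank can be approximated by classical forms of regular weight without moving the first $n$ weights. No condition is imposed on its slope.

\begin{theorem}\label{approx}
Let $x=(\theta,\delta)$ occur in the finite slope interior cohomology of $\V(h)$ in degree $d$. Let $v\in S_p$, and let $n\ge1$ satisfy $n+d\le a$. Then there are regular weights $h_j$, and eigensystems $x_j=(\theta_j,\delta_j)$ in the finite slope interior cohomology of $\V(h_j)$, such that:
\begin{enumerate}
\item the $x_j$ take values in a single finite extension of $\Q_p$, and $\theta_j\to\theta$ pointwise;
\item $\delta_j\to\delta$ pointwise on the first $n$ factors of the diagonal torus of $\GL_m(F_v)$;
\item for $\tau\mid v$, the entries of $h_{j,\tau}$ are bounded above independently of $j$;
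\item for $\tau\nmid v$, any two entries of $h_{j,\tau}$ differ by more than $1$;
\item $h_j$ converges $p$-adically to an element of $Wh$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $w$ as in Proposition~\ref{euler}. Each component $w_\tau$ satisfies $w_\tau^{-1}(1)<\dots<w_\tau^{-1}(a)$, and has length $\sum_{i\le a}(w_\tau^{-1}(i)-i)$. If $w_\tau^{-1}(n)>n$, this length is at least $a-n+1>d$, which is impossible. So $w_\tau$ fixes $1,\dots,n$. Let $W_n=\prod_{\tau\mid v}S_n\subset W_M$ be the group permuting the first $n$ coordinates at the embeddings $\tau\mid v$. It commutes with $w$.

For $g\in\X$ and an eigensystem $y$, define
$$f(g,y)=\sum_{\sigma\in W_n}\sgn(\sigma)\,\chi_y(B_w(\sigma g)).$$
By Fact~\ref{BPfacts}(4),
$$0\ne\chi_x(C_w(h))=\sum_{u\in W_M}\sgn(u)\,\chi_x(B_w(w^{-1}uh))=\sum_{u\in W_n\backslash W_M}\sgn(u)\,f(w^{-1}uh,x).$$
Hence $f(g,x)\ne0$ for some $g\in Wh$. As $f$ is alternating under $W_n$, we may assume that $g_{\tau,1}>\dots>g_{\tau,n}$ for $\tau\mid v$.

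Choose $\eta\in X^*(T)$ such that
$$\eta_{\tau,1}=\dots=\eta_{\tau,n}=0>\eta_{\tau,n+1}>\dots>\eta_{\tau,m}\quad(\tau\mid v),\qquad
\eta_{\tau,1}>\dots>\eta_{\tau,m}\quad(\tau\nmid v),$$
and such that $L(w\eta)\ne0$ for all $L\in\mathcal L$. The last condition excludes only finitely many hyperplanes, because each $L$ involves a coordinate of index greater than $a$. Put $t_j=j!$, $g_j=g+t_j\eta$ and $h_j=wg_j$. For large $j$, the weight $g_j$ is strictly dominant. So $h_j$ is regular and strictly $M$-dominant. It satisfies (3), (4), (5), and the hypothesis of Lemma~\ref{boundary}.

The group $W_n$ fixes $\eta$. For $\sigma\in W_n$, let $\mathcal Y_\sigma$ be the family of Fact~\ref{BPfacts}(6) attached to $\sigma g$, $\eta$ and the slope of $x$. Apply Lemma~\ref{split} to these families. The alternating sum over $\sigma$ of the Euler characteristics of the $\mathcal Y_{\sigma,x}$ is equal to $f(g,x)\ne0$ at $t=0$, and hence also at $t=t_j$. So for large $j$ there is an eigensystem $x_j=(\theta_j,\delta_j)$ with
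\begin{equation}\label{conv}
f(g_j,x_j)\ne0,\qquad \theta_j\to\theta,\qquad \delta_j\,\eta^{t_j}\to\delta,
\end{equation}
and the $x_j$ are defined over a single finite extension. This gives (1), and also (2), because $\eta$ is trivial on the factors in question.

It remains to show that $x_j$ is classical. By Fact~\ref{BPfacts}(1) and (4),
$$\chi_{x_j}(C(h_j))=\sum_{w'\in\MW}\ \sum_{u\in W_M}\sgn(u)\,\chi_{x_j}\big(B_{w'}(w'^{-1}uw\,g_j)\big).$$
The product $\sigma=w'^{-1}uw$ runs once through $W$. It lies in $W_n$ exactly when $w'=w$ and $u=\sigma\in W_n$, and these terms add up to $f(g_j,x_j)$.

Suppose that $\sigma\notin W_n$. Then for some $\tau$ and $i$ with $\eta_{\tau,i}>\eta_{\tau,i+1}$, the permutation $\sigma_\tau$ does not preserve $\{1,\dots,i\}$. Now $g_j-\sigma g_j$ is a non-negative combination of simple roots, in which the $i$-th simple root at $\tau$ has coefficient at least $g_{j,\tau,i}-g_{j,\tau,i+1}$. Hence $\langle g_j-\sigma g_j,\gamma\rangle\to\infty$. By \eqref{conv}, the slope of $x_j$ is $-\langle g_j,\gamma\rangle+O(1)$, which for large $j$ is less than $-\langle\sigma g_j,\gamma\rangle-c$. The term indexed by $\sigma$ then vanishes, by Fact~\ref{BPfacts}(5).

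We conclude that $\chi_{x_j}(C(h_j))=f(g_j,x_j)\ne0$ for large $j$. So $x_j$ occurs in the cohomology of $C(h_j)$, all of which is interior by Lemma~\ref{boundary}.
\end{proof}

\section{Galois representations}

We collect the results on unitary groups that we need. Parts (1) and (2) are from \cite[\S2.5]{Mok}. For (3), see \cite[Theorem 2.1.1]{BLGGT} and \cite{Caraiani}.

\begin{fact}\label{endo}
Let $G$ be the quasi-split unitary group of rank $m$.
\begin{enumerate}
\item Every discrete automorphic representation of $G$ has a parameter $\boxplus\,\pi_i[d_i]$, where $\pi_i$ is a conjugate self-dual cuspidal representation of $\GL_{n_i}(\A_F)$ and $\sum n_id_i=m$.
\item Let $\psi=\boxplus\,\pi_i$, where the $\pi_i$ are distinct and each $L(s,\pi_i,\mathrm{As}^{(-1)^{m-1}})$ has a pole at $s=1$. Fix a Whittaker datum. Each member of a local packet of $\psi$ defines a character, with values $\pm1$, of the component group of $\psi$. At each finite place some member has trivial character, and at almost all places the unramified member does. A restricted tensor product of members of the local packets occurs in the discrete spectrum if the product of their characters is trivial.
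\item If $\pi'$ is a regular algebraic, essentially conjugate self-dual, cuspidal representation, then $r_\iota(\pi')$ exists, is de Rham with the expected Hodge--Tate weights, and satisfies local-global compatibility at every finite place.
\end{enumerate}
\end{fact}

From now on $\pi$ and $v$ are as in Theorem~\ref{main}. By a \emph{cyclic tower} we mean a succession of cyclic extensions of prime degree. Every finite Galois extension of $p$-adic fields is a cyclic tower.

\begin{lemma}\label{bc}
Let $F'^+/F^+$ be a totally real cyclic extension of prime degree, which is ramified at a place that splits in $F$ and where $\pi$ is unramified. Put $F'=FF'^+$. Then the base change $\pi_{F'}$ satisfies the hypotheses of Theorem~\ref{main}.

Let $L/F_v$ be a cyclic tower over which $\pi_v$ acquires an Iwahori fixed vector. Then a succession of such extensions leads to a field $F'$, and a place $v'\mid v$ with $F'_{v'}=L$, such that every $p$-adic place of $F'^+$ splits in $F'$ and $\pi_{F'}$ has an Iwahori fixed vector at every $p$-adic place.
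\end{lemma}

\begin{proof}
The ramification hypothesis shows that $\pi$ is not isomorphic to its twist by any non-trivial character of $\mathrm{Gal}(F'/F)$. So $\pi_{F'}$ is cuspidal \cite[Chapter 3]{AC}. It is clearly conjugate self-dual, algebraic and weakly regular. Its partial Asai $L$-function is the product of the twists of that of $\pi$ by the characters of $\mathrm{Gal}(F'^+/F^+)$. None of these vanishes at $s=1$ \cite[Theorem 5.1]{Shahidi}, so $\pi_{F'}$ is odd.

By the Grunwald--Wang theorem, we may prescribe the completions of $F'^+$ above $p$ at each step. First take a quadratic extension with the same behaviour above $p$ as $F/F^+$. This makes the $p$-adic places split in the CM field, and does not change the completions of the CM field. Then choose at each $p$-adic place a cyclic tower over which $\pi$ acquires an Iwahori fixed vector, taking $L$ at a place above $v$, and realize these towers step by step.
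\end{proof}

\begin{prop}\label{iwahori}
Suppose that every $p$-adic place of $F^+$ splits in $F$, and that $\pi$ has an Iwahori fixed vector at every $p$-adic place. Then $r_\iota(\pi)|_{G_{F_v}}$ is semistable, with $\tau$-Hodge--Tate weights $\frac{n-1}{2}-\lambda_{\tau,i}$. Geometric Frobenius has the same characteristic polynomial on its Weil--Deligne representation as on $\iota^{-1}\rec(\pi_v|\det|^{(1-n)/2})$.
\end{prop}

\begin{proof}
\emph{Step 1: the auxiliary characters.}
Choose $S_p$ containing $v$, and let $\Phi$ be the resulting CM type. Let $\xi$ be a unitary Hecke character of $F$, unramified above $p$, which restricts to the quadratic character of $F/F^+$ on $\A_{F^+}^\times$ and has $\xi_\tau(z)=z/|z|$ for $\tau\in\Phi$. Let $\varpi$ be a uniformizer of $F_v$. Every embedding inducing $v$ lies in $\Phi$, so $\iota^{-1}\xi(\varpi)$ is not a $p$-adic unit. In particular it is not a root of unity.

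Put $N=2[F^+:\Q]n^2+n$ and $m=n+2N$. Choose elements of $\frac{n-1}{2}+\Z$ with
$$k_1>\dots>k_N>\lambda_{\tau,i}>k_{N+1}>\dots>k_{2N}\qquad\text{for all }\tau\text{ and }i,$$
and put $\chi_i=\xi^{2k_i}$. We take the $|k_i|$ so large that no $\chi_i(\varpi)$ is an eigenvalue of Frobenius on $\rec(\pi_v)$. Since $m\equiv n\bmod2$ and $\pi$ is odd, the parameter
$$\psi=\pi\boxplus\chi_1\boxplus\dots\boxplus\chi_{2N}$$
satisfies the hypothesis of Fact~\ref{endo}(2).

Now make one more quadratic base change as in Lemma~\ref{bc}, split at all places above $p$, and keep the same notation. This does not change $F_v$. The set $S_p$ now has at least two elements, and $|\Phi|n^2+n=N$. The real places come in pairs at which the group, the summands of $\psi$, and the Whittaker datum (chosen over the old field) are identical.

\emph{Step 2: a class of small degree.}
For $\tau\in\Phi$, put
$$h_\tau=(k_1,\dots,k_N,\lambda_{\tau,1},\lambda_{\tau,3},\dots\ ;\ \lambda_{\tau,2},\lambda_{\tau,4},\dots,k_{N+1},\dots,k_{2N}).$$
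By weak regularity, $h$ is strictly $M$-dominant. There is a $w\in\MW$, with equal components at paired places, such that $w^{-1}h$ is dominant and $d=\ell(w)$ is the number of triples $(\tau,i,j)$ with $i\le a<j$ and $h_{\tau,i}<h_{\tau,j}$. These triples involve only the entries $\lambda_{\tau,i}$. So $d\le|\Phi|n^2$, and $n+d\le N\le a$.

By Clozel's purity lemma \cite[Lemme 4.9]{Clozel}, the parameter of $\psi$ at $\tau$ is $\bigoplus_i(z/\bar z)^{h_{\tau,i}}$. Thus the limit of discrete series $\Pi(h,w)$ belongs to the archimedean packet of $\psi$. Its components at paired places define the same character of the component group, so the product of the archimedean characters is trivial. At each finite place, take the member with trivial character. Fact~\ref{endo}(2) gives a discrete automorphic representation $\Pi$ with parameter $\psi$ and $\Pi_\infty=\Pi(h,w)$. It is tempered at infinity, and therefore cuspidal \cite{Wallach}. By Fact~\ref{aut}, it contributes to the interior cohomology of $\V(h)$ in degree $d$, for a suitable $K^p$.

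The finite slope part of the $K_p$-invariants of an admissible representation is, up to a modulus character, the space of $T(\Z_p)$-invariants in its Jacquet module. Let $\varpi_i$ be the diagonal matrix with $\varpi$ in position $i$ and $1$ elsewhere. It follows that there are constants $c_1,\dots,c_m$ with the following property. If $\delta$ occurs in the finite slope part of an irreducible representation $\Sigma$ of $\GL_m(F_v)$, then $\Sigma$ is a subquotient of an unramified principal series, and the eigenvalues of Frobenius on $\iota^{-1}\rec(\Sigma|\det|^{(1-m)/2})$ are the numbers $c_i\delta(\varpi_i)$.

For each $v'\in S_p$, the representation $\Pi_{v'}$ is the irreducible induction $\pi_{v'}\times\chi_{1,v'}\times\dots\times\chi_{2N,v'}$. By the geometric lemma, we may choose an eigensystem $x=(\theta,\delta)$ of $\Pi$ such that
$$\alpha_i:=c_i\delta(\varpi_i),\qquad 1\le i\le n,$$
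are the eigenvalues of Frobenius on $\iota^{-1}\rec(\pi_v|\det|^{(1-m)/2})$, counted with multiplicity.

\emph{Step 3: approximation.}
Apply Theorem~\ref{approx} to $x$. By Fact~\ref{aut}, the eigensystem $x_j$ comes from a discrete automorphic representation $\Pi_j$ with infinitesimal character $h_j$. Let $\boxplus\,\pi_i[d_i]$ be its parameter. If some $d_i>1$, then every $h_{j,\tau}$ has two entries differing by $1$. This contradicts Theorem~\ref{approx}(4), since some $\tau\in\Phi$ does not divide $v$. So all $d_i=1$, and we may put
$$r_j=\bigoplus_ir_\iota\big(\pi_i|\det|^{(n_i-m)/2}\big).$$
By Fact~\ref{endo}(3), $r_j$ is unramified outside $S$ and semistable at $v$. Its Hodge--Tate weights at $v$ are the numbers $\frac{m-1}{2}-h_{j,\tau,i}$ for $\tau\mid v$, which are bounded below independently of $j$. The polynomial $P_{r_j}$, formed at $v$, is divisible by $\prod_{i\le n}(X-c_i\delta_j(\varpi_i))$, and $c_i\delta_j(\varpi_i)\to\alpha_i$ for $i\le n$.

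The traces of all the $r_j$ lie in one finite extension of $\Q_p$. As they have dimension $m$, we may enlarge $E$ and conjugate so that they all take values in $\GL_m(\OL_E)$. By the Hermite--Minkowski theorem, there are only finitely many continuous homomorphisms from $G_{F,S}$ to any given finite group. So, after passing to a subsequence, the $r_j$ converge uniformly to a representation $r$. Since $\theta_j\to\theta$, the Chebotarev density theorem gives
\begin{equation}\label{limit}
r^{\ssi}\simeq r_\iota(\pi)(-N)\oplus\bigoplus_{i=1}^{2N}r_\iota\big(\chi_i|\cdot|^{(1-m)/2}\big).
\end{equation}

\emph{Step 4: periods.}
By Proposition~\ref{periods}, the polynomial $Q=\prod_{i\le n}(X-\alpha_i)$ divides $P_r$. By left exactness, it divides the product of the polynomials $P_V$ as $V$ runs over the summands in \eqref{limit}. The $2N$ characters are crystalline at $v$, and by Step 1 their Frobenius eigenvalues are not roots of $Q$. Hence $Q$ divides $P_{r_\iota(\pi)(-N)}$. This polynomial has degree at most $n$, so it is equal to $Q$. Thus $r_\iota(\pi)$ is semistable at $v$, with the stated characteristic polynomial.

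Finally, the Sen polynomial varies continuously in families \cite{Sen}. By Theorem~\ref{approx}(5), the Sen weights of $r$ at $\tau\mid v$ are the numbers $\frac{m-1}{2}-h_{\tau,i}$. Removing the weights of the characters in \eqref{limit} and untwisting gives the stated Hodge--Tate weights.
\end{proof}

We can now deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $L/F_v$ be any cyclic tower over which $\pi_v$ acquires an Iwahori fixed vector. By Lemma~\ref{bc} and Proposition~\ref{iwahori}, $r_\iota(\pi)|_{G_L}$ is semistable with the stated Hodge--Tate weights, and any geometric Frobenius element of $W_L$ has the same characteristic polynomial on the two sides of (3). Such an $L$ always exists, and this proves (1).

If $\pi_v$ has an Iwahori fixed vector, we may take $L=F_v$. If $\pi_v$ is moreover unramified, then, because it is generic, no two of its Satake parameters have ratio equal to the order of the residue field. The monodromy operator on $D_\st$ must then vanish. This proves (2).

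For (3), let $K/F_v$ be a finite Galois extension over which $\rec(\pi_v)^{\ssi}$ is a sum of characters. We may take $K=F_v$ if $\pi_v$ is a subquotient of a principal series. Let $\sigma\in W_K$ map to a positive power of geometric Frobenius. Let $L/K$ be the abelian extension whose norm group is generated by the image of $\sigma$ in $K^\times$ and an open subgroup of $\OL_K^\times$ on which all these characters are trivial. Then $L/F_v$ is a cyclic tower over which $\pi_v$ acquires an Iwahori fixed vector, and $\sigma$ is a geometric Frobenius element of $W_L$. So $\sigma$ has the same trace on the two sides of (3). The traces of such elements determine a semisimple representation of $W_K$.
\end{proof}

\begin{remark}\label{limits}
We do not show that the monodromy operator of $r_\iota(\pi)|_{G_{F_v}}$ is as large as that of $\pi_v$. When $\pi_v$ is not a subquotient of a principal series, we identify the Weil group representation only after the restriction described in Theorem~\ref{main}(3). The argument also takes place in characteristic zero. It does not treat torsion classes, which are the subject of \cite{CS} in weight one, since the passage from $\pi$ to $\Pi$ uses the endoscopic classification.
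\end{remark}

\begin{remark}
Like the construction of $r_\iota(\pi)$ in \cite{FP}, the proof relies on \cite{Mok}, and hence on the stabilization of the twisted trace formula. Only quasi-split unitary groups are used.
\end{remark}

\end{document}
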